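\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\F{\mathbb F}
\def\K{\mathbb K}
\def\R{\mathbb R}
\def\fX{\mathfrak X}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\cX{\mathcal X}
\def\cZ{\mathcal Z}
\def\les{\lesssim}
\def\ges{\gtrsim}
\def\eps{\varepsilon}

\begin{document}

\title[Point--Curve Incidences and Cross-Ratios]{Bounds on Point--Curve Incidences and Cross-Ratios in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Pach--Sharir incidence bound for a $d$-dimensional algebraic family of plane curves holds over every field, up to an $\eps$ in the exponent and a necessary term depending on the characteristic. This gives an essentially sharp fifth moment estimate for M\"obius transformations of a finite set. We deduce that small sets in prime fields have superquadratically many cross-ratios. Using this moment as Macourt, Petridis, Shkredov and Shparlinski use collinear quadruples, we also pass the threshold for the additive energy of reciprocals of differences.
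\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a field of characteristic $p$. Given a set $\cP\subseteq\F^2$ of $P$ points and a set $\cC$ of $C$ irreducible curves of bounded degree, we study the number of incidences
\[
I(\cP,\cC)=|\{(q,\gamma)\in\cP\times\cC:~q\in\gamma\}| \,.
\]
The curves are taken from an algebraic family of dimension $d$. Thus $d=2$ for lines, $d=3$ for circles and for graphs of M\"obius transformations, and $d=5$ for conics.

Over $\R$, Pach and Sharir~\cite{PS} extended the Szemer\'edi--Trotter theorem~\cite{ST} to curves with $d$ degrees of freedom, in the form
\begin{equation}\label{eq:PS}
I(\cP,\cC)=O\left(P^{d/(2d-1)}C^{(2d-2)/(2d-1)}+P+C\right).
\end{equation}
With an $\eps$ in the exponent, this is also known for real $d$-dimensional families~\cite{FPSSZ} and over the complex numbers~\cite{SSZ}. For real algebraic curves and $d\ge3$, Sharir and Zahl~\cite{SZ} have a stronger bound. All these proofs depend on the topology of $\R$.

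In positive characteristic the subject began with Bourgain, Katz and Tao~\cite{BKT}. For lines, the bound of Stevens and de Zeeuw~\cite{SdZ} was recently superseded by that of Lewko~\cite{Lew}, who proved
\begin{equation}\label{eq:Lew}
I(\cP,\cC)=O\left((PC)^{2/3}+P+C+PC/p\right).
\end{equation}
See Miao and Xie~\cite{MX} for an independent result of this kind, and~\cite{QH} for a related Zarankiewicz-type theorem.

Larger families have been treated by reduction to lines~\cite{MW,MPW,WW}. The strongest general result known to us is due to Makhul and Warren~\cite{MW}. For the family of all curves of degree $e\ge2$, where $d=\binom{e+2}2-1$, they obtain
\begin{equation}\label{eq:MW}
I(\cP,\cC)=O\left((PC)^{d/(d+1)}+PC^{(d-2)/(d-1)}+C+PC/p\right).
\end{equation}
This leaves open whether~\eqref{eq:PS} survives in positive characteristic for any $d\ge3$.

This question is related to the work of Macourt, Petridis, Shkredov and Shparlinski~\cite{MPSS} on the energy of the weighted set $\cA-\cA$. They use the H\"older inequality to bound a higher energy by a moment of the number of points of $\cA\times\cA$ on a line, that is, by the number of collinear quadruples. Shkredov's eigenvalue method~\cite{Shk} then plays this moment against a second incidence bound, and the combination passes the threshold at which each estimate stops on its own. To apply the idea to projective rather than affine maps, one needs the corresponding moment for M\"obius transformations. The critical moment is the fifth, and bounding it calls for~\eqref{eq:PS} with $d=3$.

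Here we answer the question for all $d$. Over every field we prove~\eqref{eq:PS}, with the additional term $PC/p$ and an arbitrarily small power loss, see Theorem~\ref{thm:main} below. Our hypothesis concerns the dimension of the family, rather than the combinatorial notion of degrees of freedom in~\cite{PS}. The result is of interest for $d\ge3$, and we do not reach the real bound of~\cite{SZ}.

This part of the argument is a polynomial method. As in Lewko's proof, we adjoin variables of small degree and expand along the curves. We also use Wronskians, in the manner of~\cite{GK,SV}. The main additional ingredient is a weighted and nondegenerate converse to B\'ezout's inequality, related to results of Chardin and Philippon~\cite{CP} and Walsh~\cite{Wal}.

We then turn to applications. The fifth moment is estimated in Theorem~\ref{thm:fifth}. In Theorem~\ref{thm:cross} we show that a set of $A\le p^{11/32}$ elements has at least $A^{24/11-o(1)}$ cross-ratios, whereas~\eqref{eq:Lew} applied to collinear triples gives the exponent $2$. In Theorem~\ref{thm:J} we combine the fifth moment with the eigenvalue method, following~\cite{MPSS}, to bound the energy of the reciprocals of differences.

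\section{Notation}

We write $\K$ for the algebraic closure of $\F$. In characteristic zero we put $p=\infty$ and $1/p=0$. Finite sets are denoted by calligraphic letters and their sizes by the corresponding roman letters.

The constants implied by $O$, $\ll$ and $\gg$ may depend on $\eps$, $\eta$, the number of variables and the parameters $d,e,\Delta$ introduced below. They never depend on the field. In Section~\ref{sec:app}, $U\les V$ and $V\ges U$ mean that $U\ll A^\eps V$ for every $\eps>0$.

Varieties are reduced but may be reducible, and the degree of a variety is the sum of the degrees of its components. We use two forms of B\'ezout's inequality, see~\cite[Sections~8.4 and~12.3]{Ful}. The isolated common zeros of $n$ polynomials in $n$ variables, counted with multiplicity, number at most the product of the degrees. On a variety $Y$ of dimension at most $j$, any collection of polynomials of degree at most $T\ge1$ has at most $T^j\deg Y$ isolated common zeros.

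\section{Some combinatorial quantities}

A \emph{curve} is an absolutely irreducible polynomial in two variables, up to a scalar, which we identify with its zero set in $\K^2$. We say that $\cC$ \emph{lies in a $d$-dimensional family} if its members belong to a variety $\fX$, of dimension at most $d$ and degree at most $\Delta$, in the projective space of polynomials of degree at most $e$. Throughout, $d\ge2$.

For a finite set $\cA\subseteq\F$ we consider the following.
\begin{itemize}
\item For $g\in\mathrm{PGL}_2(\F)$ we let $m(g)=|\{a\in\cA:~g(a)\in\cA\}|$, and put
\[
Q_5(\cA)=\sum_{g:~m(g)\ge3}m(g)^5 \,.
\]
\item $R(\cA)$ is the number of values of the cross-ratio
\[
[a_1,a_2,a_3,a_4]=\frac{(a_4-a_1)(a_3-a_2)}{(a_4-a_2)(a_3-a_1)}
\]
at distinct $a_1,\ldots,a_4\in\cA$.
\item $J(\cA)$ is the number of solutions, with nonzero denominators, of
\[
\frac1{a_1-a_2}+\frac1{a_3-a_4}=\frac1{a_5-a_6}+\frac1{a_7-a_8},\qquad a_1,\ldots,a_8\in\cA \,.
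\]
\end{itemize}

\section{A converse to B\'ezout's inequality}

For $Y\subseteq\K^n$, let $H_Y(T)$ be the dimension of the space of functions on $Y$ given by polynomials of degree at most $T$. The following bounds are essentially those of~\cite{Cha,CP}. We include a proof that is valid in every characteristic.

\begin{lemma}\label{lem:Hilb}
Let $Y\subseteq\K^n$ be a variety of pure dimension $j$. Then
\[
H_Y(T)\le (T+1)^j\deg Y \,.
\]
If $Y$ is a union of components of the common zero set of some polynomials of degree at most $T_0$, then for $T\ge nT_0$ we also have
\[
H_Y(T)\ge\binom{T-nT_0+j}{j}\deg Y \,.
\]
\end{lemma}

\begin{proof}
For the upper bound we may take $Y$ irreducible. A polynomial of degree at most $T$ which vanishes on $T+1$ general hyperplane sections of $Y$ vanishes on $Y$, by B\'ezout's theorem. Now use induction on $j$.

For the lower bound we may assume $j<n$. Choose general affine coordinates $(t,z)\in\K^j\times\K^{n-j}$. The subspace $t=0$ meets $Y$ transversally in $\deg Y$ smooth points, none of which lies on another component of the zero set. On this subspace they are isolated common zeros of $n-j$ general linear combinations $f_i$ of the given polynomials. Write
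\[
f_i(z)-f_i(z')=\sum_l b_{il}(z,z')(z_l-z'_l),\qquad B=\det(b_{il}) \,,
\]
with $\deg b_{il}\le T_0$.

Let $\xi$ be one of our points and let $\mathcal O$ be the local algebra of the system $f_i(z')=0$ at $\xi$. The element $B(\xi,\cdot)$ generates the socle of $\mathcal O$, see~\cite[Section~2.3]{BH}, and so is nonzero. If $\xi'\ne\xi$ is another zero, Cramer's rule gives $B(\xi',z')(\xi'_l-z'_l)=0$ in $\mathcal O$ for all $l$. One of the factors $\xi'_l-z'_l$ is a unit, so $B(\xi',\cdot)=0$ in $\mathcal O$. Applying a suitable linear functional on $\mathcal O$ to $B(z,\cdot)$, we obtain a polynomial $B_\xi(z)$ of degree at most $nT_0$ which is nonzero at $\xi$ and vanishes at the other points.

The products $t^\alpha B_\xi(z)$ are linearly independent on $Y$. Indeed, in a nontrivial sum $\sum_\xi c_\xi(t)B_\xi(z)$, choose $\xi$ for which $c_\xi$ has the least order at $t=0$. Since $t$ is a system of local parameters on $Y$ at $\xi$, the sum has exactly this order there. Counting the products with $|\alpha|\le T-nT_0$ finishes the proof.
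\end{proof}

Given positive integer weights $w_1,\ldots,w_n$ for the variables, we write $\deg_w$ for the weighted degree.

\begin{lemma}\label{lem:conv}
Let $\eps>0$ and let $p$ be sufficiently large in terms of $n$ and $\eps$. Suppose that $W=w_1\cdots w_n$ is nonzero in $\K$. Every finite nonempty set $\cS\subseteq\K^n$ has a subset $\cS'$ with $S'\gg S(WS)^{-\eps}$ for which there are polynomials $g_1,\ldots,g_n$ that vanish on $\cS'$, have independent differentials at each point of $\cS'$, and satisfy
\[
\deg_wg_1\cdots\deg_wg_n\ll WS \,.
\]
\end{lemma}

\begin{proof}
We first find equations with isolated zeros, and then remove the multiplicities.

After a translation, no point of $\cS$ has a zero coordinate. Put $\varphi(z)=(z_1^{w_1},\ldots,z_n^{w_n})$. For nonempty $\cR\subseteq\cS$, let $\Delta_i(\cR)$ be the least degree of a variety of pure codimension $i$ containing $\varphi^{-1}(\cR)$. Then $\Delta_0=1$, $\Delta_n=WR$ and $1\le\Delta_i\le WR$. Choose $\cS_0\subseteq\cS$ to maximise $R\prod_{i<n}\Delta_i(\cR)^{-\eps/n}$. Comparison with $\cS$ gives $S_0\ge S(WS)^{-\eps}$. Since each $\Delta_i$ is monotone, we also have
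\begin{equation}\label{eq:stable}
\Delta_i(\cR)\gg\Delta_i(\cS_0)\quad\text{if }\cR\subseteq\cS_0,\ R\ge S_0/(2n),\ i<n \,.
\end{equation}

Let $\log\tau_1\le\dots\le\log\tau_n$ be the successive slopes of the greatest convex minorant of $i\mapsto\log\Delta_i(\cS_0)$. Then $\tau_1\ge1$ and
\[
\tau_1\cdots\tau_i\le\Delta_i(\cS_0),\qquad \tau_1\cdots\tau_n=WS_0 \,.
\]
Moreover, for each $i\ge1$ there is $j\ge i$ with
\begin{equation}\label{eq:vertex}
\Delta_j(\cS_0)=\tau_1\cdots\tau_{i-1}\tau_i^{\,j-i+1} \,.
\end{equation}
Put $T_0=0$ and $T_i=\lceil\kappa_i\tau_i\rceil$, where the constants $\kappa_i$ are chosen successively and are large. In particular $T_i\ge2nT_{i-1}$. Let $Z_i$ be the common zero set of the polynomials of degree at most $T_i$ that vanish on $\varphi^{-1}(\cS_0)$, so that $Z_0=\K^n$. It is invariant under multiplication of each $z_l$ by $w_l$th roots of unity.

Let $\cR_i$ consist of the points of $\cS_0$ at whose preimages $Z_{i-1}$ has codimension at least $i-1$, while $Z_i$ has codimension less than $i$. We claim that $R_i<S_0/(2n)$. Suppose not, and let $Y$ be the union of the components of $Z_i$ of codimension less than $i$ through these preimages. As $Z_i\subseteq Z_{i-1}$, each of them is a component of $Z_{i-1}$ of codimension $i-1$. By~\eqref{eq:stable} we have $\deg Y\gg\tau_1\cdots\tau_{i-1}$. Using $Y\subseteq Z_i$, both parts of Lemma~\ref{lem:Hilb} and~\eqref{eq:vertex}, we get
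\begin{align*}
\tau_1\cdots\tau_{i-1}T_i^{n-i+1}&\ll H_Y(T_i)\le H_{\varphi^{-1}(\cS_0)}(T_i)\\
&\ll\tau_1\cdots\tau_{i-1}\tau_i^{\,j-i+1}T_i^{n-j} \,.
\end{align*}
The implied constants do not depend on $\kappa_i$, so this is false for large $\kappa_i$. The claim follows. Hence, above at least half of the points of $\cS_0$, every $Z_i$ has codimension at least $i$.

Decomposing by characters of the group of roots of unity, we see that the space defining $Z_i$ is spanned by polynomials $z^\beta G(\varphi(z))$, where $G$ vanishes on $\cS_0$ and $\deg_wG\le T_i$. Take a general such polynomial $G_i$ for each $i$. Then at least half of the points of $\cS_0$ are isolated common zeros of $G_1,\ldots,G_n$. The map $\varphi$ is \'etale above them, so by B\'ezout's inequality their multiplicities add up to at most $T_1\cdots T_n/W\ll S_0$. Thus at least $S_0/4$ of them have multiplicity at most some constant $\mu$. We assume $p>\mu$ and keep only these points.

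We now construct $g_i$ inductively with $\deg_wg_i\ll T_i$, keeping a constant proportion of the points at each step. Suppose that $g_1,\ldots,g_{i-1}$ vanish and have independent differentials at the remaining points. At such a point $\xi$ they define a smooth germ $V$ of dimension $n-i+1$.

One of $G_1,\ldots,G_i$ has order at most $\mu$ on $V$ at $\xi$. For otherwise the local algebra of $G_1,\ldots,G_n$ at $\xi$ would map onto
\[
\mathcal O_{V,\xi}/(G_{i+1},\ldots,G_n,\mathfrak m_\xi^{\mu+1}) \,,
\]
which has length greater than $\mu$ because $\mathcal O_{V,\xi}/(G_{i+1},\ldots,G_n)$ has positive dimension. By pigeonholing, we may assume that the same polynomial $G_l$, with $l\le i$, has the same order $\nu\in[1,\mu]$ at all remaining points.

For general constant covectors $v_{i+1},\ldots,v_n$, define a derivation by
\[
\delta g=\det(dg_1,\ldots,dg_{i-1},dg,v_{i+1},\ldots,v_n) \,.
\]
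It is tangent to $V$, and its direction at $\xi$ is general in the tangent space of $V$. Since $\nu!\ne0$ in $\K$, we have $\delta^{\nu-1}G_l(\xi)=0$ and $\delta^\nu G_l(\xi)\ne0$ at every remaining point. Put $g_i=\delta^{\nu-1}G_l$. Its differential is independent of the preceding ones, and
\[
\deg_wg_i\le T_i+\mu\sum_{j<i}\deg_wg_j\ll T_i \,.
\]
As $T_1\cdots T_n\ll WS$, the lemma follows.
\end{proof}

\section{A new bound on $I(\cP,\cC)$}

Let $\cC$ lie in a $d$-dimensional family $\fX$. We may assume that $p$ and $C$ are large, as Theorem~\ref{thm:main} below is trivial otherwise. After splitting $\cC$ into $O(1)$ classes, we may also assume that all its curves have degree exactly $e$ and that $\fX$ is irreducible of positive dimension. A general linear change of the coordinates $x,y$ makes the coefficient of $y^e$ nonzero for every curve. Each $\gamma\in\cC$ then has a unique equation
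\[
c_{00}+\Psi(x,y,c')=0,\qquad \Psi=y^e+\sum_{\substack{i+j\le e\\ (i,j)\ne(0,0),(0,e)}}c_{ij}x^iy^j \,.
\]
We write $c=(c_{00},c')\in\K^M$ for the coefficients, and regard $\fX$ as a subvariety of $\K^M$.

Lift $\gamma$ to the curve $\Gamma=\gamma\times\{c'(\gamma)\}$ in the space $\K^{M+1}$ with coordinates $(x,y,c')$. This is the fibre over $c(\gamma)$ of the map
\[
\pi(x,y,c')=(-\Psi(x,y,c'),c') \,.
\]
For $q\in\K^2$, the map $\pi$ identifies $\{q\}\times\K^{M-1}$ with the hyperplane $\Pi_q\subseteq\K^M$ of equations vanishing at $q$. We record the following fact.
\begin{itemize}
\item[$(*)$] For $\gamma\in\cC$ and $0\ne v\in\K^M$, there are at most $e^2$ points $q\in\gamma$ for which $v$ is parallel to $\Pi_q$.
\end{itemize}
Indeed, $\sum v_{ij}x^iy^j$ has no term $y^e$, so it is not a multiple of the equation of $\gamma$.

A \emph{relation} for $\cB\subseteq\cC$ is a polynomial in $x,y,c'$ that vanishes on the lifts of all curves of $\cB$. Give $x,y$ weight $1$ and the coordinates of $c'$ an integer weight $a\ge1$. For $i\le M$, let $h_i(\cB,a)$ be the least $h$ such that for each $\gamma\in\cB$ there are $i$ relations for $\cB$, of weighted degree at most $h$, whose differentials are independent at a general point of $\Gamma$. These numbers are nondecreasing in $i$, do not increase when $\cB$ is replaced by a subset, and satisfy
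\begin{equation}\label{eq:cont}
h_i(\cB,ab)\le b\,h_i(\cB,a)\qquad(b=1,2,\ldots) \,.
\end{equation}

\begin{lemma}\label{lem:rel}
Let $0<\eta<1$, $a\le C$ and $a<p$. Every nonempty $\cB\subseteq\cC$ has a subset $\cB'$ with $B'\gg C^{-\eta}B$ and
\[
h_1(\cB',a)\cdots h_M(\cB',a)\ll C^{1+\eta}a^{M-1} \,.
\]
\end{lemma}

\begin{proof}
Choose $N=C^{M+2}$ points on the lift of each curve of $\cB$. Apply Lemma~\ref{lem:conv} to these $BN$ points, with $W=a^{M-1}$ and $\eps=\eta/(2M+2)$. We obtain a proportion $\gg C^{-\eta}$ of the points, and polynomials $g_1,\ldots,g_{M+1}$ of weighted degrees $t_1\le\dots\le t_{M+1}$, with
\[
t_1\cdots t_{M+1}\ll a^{M-1}CN \,.
\]
For a suitable $N'\gg C^{-\eta}N$, the set $\cB'$ of curves that retain at least $N'$ points has size $B'\gg C^{-\eta}B$.

If $et_i<N'$, then $g_i$ is a relation for $\cB'$. All $M+1$ polynomials cannot vanish on a curve through a point where their differentials are independent, so $et_{M+1}\ge N'$. Therefore
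\[
t_1\cdots t_M\ll C^{1+\eta}a^{M-1}\le C^{M+\eta} \,.
\]
As $C$ is large, this gives $et_M<N'$. Hence $g_1,\ldots,g_M$ are relations for $\cB'$ and $h_i(\cB',a)\le t_i$.
\end{proof}

The next lemma is where the characteristic restricts the degrees.

\begin{lemma}\label{lem:rows}
Let $\cB\subseteq\cC$ with $B\ge a$, write $h_i=h_i(\cB,a)$, and suppose that $h_{M-1}\le p/(2e)$. There are sets $\cE_\gamma\subseteq\gamma$ of size $O(a)$ such that, for each $q\in\K^2$, the number $K$ of curves $\gamma\in\cB$ with $q\in\gamma\setminus\cE_\gamma$ satisfies
\[
K\ll\prod_{i=1}^{M-1}\frac{h_i}a\qquad\text{and}\qquad K\ll\left(\frac{h_{M-1}}a\right)^{d-1}.
\]
\end{lemma}

\begin{proof}
A nonzero relation of weighted degree less than $a$ would be a polynomial in $x,y$ alone, vanishing on at least $a$ curves. This is impossible, so $h_1\ge a$.

The derivation $\partial=\Psi_y\partial_x-\Psi_x\partial_y$ kills the components of $\pi$, and so takes relations to relations. It raises the degree in $c'$ by at most one.

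Fix $\gamma\in\cB$. Since $p>e$, the polynomial $\Psi_y$ has only $O(1)$ zeros on $\gamma$, and we put them in $\cE_\gamma$. Away from them, $x$ and the components of $\pi$ are local coordinates along $\Gamma$. Thus for a relation $Q$ we have $dQ=\pi^*\omega$ on $\Gamma$, where $\omega$ is a covector on $\K^M$ whose entries are rational functions on $\gamma$. Explicitly,
\[
\omega_{00}=-Q_y/\Psi_y,\qquad \omega_{ij}=Q_{c_{ij}}+x^iy^j\omega_{00} \,.
\]
In these local coordinates $\partial=\Psi_y\partial_x$, and $\partial_xQ$ vanishes on $\Gamma$. Hence the covector attached to $\partial Q$ is $\partial\omega$.

Choose relations $Q_1,\ldots,Q_{M-1}$ of weighted degrees at most $h_1,\ldots,h_{M-1}$ whose covectors $\omega_i$ are independent at some point $q_0\in\gamma$. Let $U_i$ be the $\K$-span of the entries of $\Psi_y\omega_i$. It has dimension at most $M$, and its members are restrictions to $\gamma$ of polynomials of degree at most $h_i+e$. At a smooth point, a nonzero member therefore has order at most $e(h_i+e)<p$.

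It follows that the Wronskian of $U_i$ with respect to $\partial$ is nonzero on $\gamma$. To see this, take a point with $\Psi_y\ne0$ and a basis of $U_i$ with distinct orders there. The leading coefficient of the Wronskian is a nonzero multiple of the Vandermonde determinant of these orders, which are distinct in $\K$.

The Wronskian is a polynomial of degree $O(h_i)$. Put $L_i=\lceil h_i/a\rceil$, and add to $\cE_\gamma$ the $O(a)$ points at which the Wronskian has order at least $L_i$. At any other point $q$, every nonzero member of $U_i$ has order less than $L_i+M$. Consequently, if $v\in\K^M$ is annihilated by all the covectors
\begin{equation}\label{eq:jets}
(\partial^j\omega_i)(q),\qquad 0\le j<L_i+M \,,
\end{equation}
then $\omega_i\cdot v$ vanishes identically on $\gamma$. In other words, $\omega_i(q_0)$ lies in the span of the covectors~\eqref{eq:jets}.

The common kernel of $\omega_1(q_0),\ldots,\omega_{M-1}(q_0)$ is a line. By $(*)$, after adding $O(1)$ points to $\cE_\gamma$, these covectors remain independent on $\Pi_q$ for all $q\in\gamma\setminus\cE_\gamma$. Applying $(*)$ to the difference of two points of $\fX$, we may also ensure that $\fX\not\subseteq\Pi_q$ for such $q$.

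Now fix $q$. The polynomials $(\partial^jQ_i)(q,c')$ with $j<L_i+M$ have degree $O(h_i/a)$ in $c'$. They vanish at $c'(\gamma')$ for every $\gamma'\in\cB$ through $q$. Their differentials at $c'(\gamma)$ are the restrictions of~\eqref{eq:jets} to $\Pi_q$.

For a sufficiently large implied constant, let $f_i$ be a general polynomial on $\Pi_q$ of degree $O(h_i/a)$ that vanishes at all curves of $\cB$ through $q$. By what we have shown, $f_1,\ldots,f_{M-1}$ have independent differentials at each of the $K$ curves being counted. These curves are thus isolated common zeros, both on $\Pi_q$ and on $\fX\cap\Pi_q$. If $K>0$, the latter variety has dimension at most $d-1$ and bounded degree. The two forms of B\'ezout's inequality give the two bounds.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\F$ be any field, let $\cC$ lie in a $d$-dimensional family, and let $\eps>0$. For every finite $\cP\subseteq\F^2$,
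\begin{equation}\label{eq:main}
I(\cP,\cC)\ll C^\eps\left(P^{d/(2d-1)}C^{(2d-2)/(2d-1)}+P+\frac{PC}p\right)+C \,.
\end{equation}
More precisely, for every $u\ge1$ there are sets $\cE_\gamma\subseteq\gamma$ of size $O(u)$ such that each $q\in\K^2$ satisfies
\begin{equation}\label{eq:local}
|\{\gamma\in\cC:~q\in\gamma\setminus\cE_\gamma\}|\ll C^\eps\left(1+\frac Cp+\left(\frac Cu\right)^{1-1/d}\right).
\end{equation}
\end{theorem}

\begin{proof}
Summing~\eqref{eq:local} over $\cP$ and adding the $O(uC)$ exceptional incidences gives~\eqref{eq:main}, on taking
\[
u=\max\{1,\,P^{d/(2d-1)}C^{-1/(2d-1)}\} \,.
\]

To prove~\eqref{eq:local} we may assume $u\le\min\{C,p-1\}$, since replacing a larger $u$ by this value changes the right side by a bounded factor. Fix a small $\eta>0$ and put $b=\lceil C^\eta\rceil$. Call the powers of $b$ in $[1,u]$ \emph{scales}. There are at most $1+1/\eta$ of them.

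Let $\cB_0\subseteq\cC$ be nonempty. Apply Lemma~\ref{lem:conv}, with all weights equal to $1$ and exponent $\eta$, to its coefficient vectors. Then apply Lemma~\ref{lem:rel} with exponent $\eta^2$ at each scale in turn. This gives $\cB\subseteq\cB_0$ with $B\gg C^{-3\eta}B_0$ and the following two properties. First, there are polynomials $G_1,\ldots,G_M$ on $\K^M$, of degrees $t_1\le\dots\le t_M$ with $t_1\cdots t_M\ll C$, which vanish and have independent differentials at $c(\gamma)$ for all $\gamma\in\cB$. Second, at every scale $a$,
\begin{equation}\label{eq:prod}
h_M(\cB,a)\prod_{i=1}^{M-1}\frac{h_i(\cB,a)}a\ll C^{1+\eta} \,.
\end{equation}
We now choose exceptional sets for $\cB$. Let $K$ denote the largest number of its curves for which a single point lies in $\gamma\setminus\cE_\gamma$.

If $B\le u$, let $\cE_\gamma$ consist of the intersections of $\gamma$ with the other curves of $\cB$. Then $K\le1$. So assume $B>u$.

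If $(e+1)t_M>p/(2e)$, apply $(*)$ to the common kernel of $dG_1,\ldots,dG_{M-1}$ at $c(\gamma)$. For all but $O(1)$ points $q\in\gamma$, the vector $c(\gamma)$ is an isolated zero of $G_1,\ldots,G_{M-1}$ on $\Pi_q$. Hence
\[
K\le t_1\cdots t_{M-1}\ll C/p \,.
\]

Otherwise the relations $G_i\circ\pi$ show that $h_{M-1}(\cB,1)\le p/(2e)$. Let $a$ be the largest scale for which $h=h_{M-1}(\cB,a)$ is at most $p/(2e)$. Lemma~\ref{lem:rows} and~\eqref{eq:prod} give
\begin{equation}\label{eq:two}
K\ll C^{1+\eta}/h,\qquad K^{1/(d-1)}\ll h/a \,.
\end{equation}
If $a$ is not the last scale, then $h>p/(2eb)$ by~\eqref{eq:cont}, and so $K\ll C^{1+2\eta}/p$. If it is the last, then $a>u/b$, and multiplying the inequalities~\eqref{eq:two} yields $K\ll(C^{1+2\eta}/u)^{1-1/d}$.

In every case
\[
K\ll C^{2\eta}\left(1+C/p+(C/u)^{1-1/d}\right).
\]
Start from $\cB_0=\cC$, remove $\cB$, and repeat. This exhausts $\cC$ in $O(C^{3\eta}\log C)$ steps. Adding the bounds and taking $\eta\le\eps/6$ proves~\eqref{eq:local}.
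\end{proof}

The term $PC/p$ cannot be omitted. It is attained when $\cP=\F_p^2$ and $\cC$ consists of the graphs of all polynomials of degree less than $d$.

\begin{cor}\label{cor:rich}
In the setting of Theorem~\ref{thm:main}, suppose that every curve of $\cC$ contains at least $t$ points of $\cP$, where $t$ exceeds a sufficiently large constant multiple of $1+C^\eps P/p$. Then
\[
C\ll C^{d\eps}\left(\frac{P^d}{t^{2d-1}}+\frac Pt\right).
\]
\end{cor}

\begin{proof}
Take $u$ to be a small constant multiple of $t$, so that $|\cE_\gamma|\le t/2$. Then~\eqref{eq:local} gives
\[
tC\ll PC^\eps\left(1+C/p+(C/t)^{1-1/d}\right).
\]
The middle term can be absorbed into the left side, and the result follows on rearranging.
\end{proof}

The corresponding bound behind~\eqref{eq:MW} is $P^d/t^{d+1}+P^{d-1}/t^{d-1}$, see~\cite[Proposition~1]{MW}. For conics, for instance, Corollary~\ref{cor:rich} replaces $P^5/t^6+P^4/t^4$ by $P^5/t^9+P/t$, up to the small power loss.

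\section{Applications}\label{sec:app}

We begin with the projective counterpart of the bound on collinear quadruples used in~\cite{MPSS}. In the proofs we may assume that $A$ is large.

\begin{theorem}\label{thm:fifth}
Every finite set $\cA\subseteq\F$ satisfies
\[
Q_5(\cA)\les A^6+A^{10}/p^2 \,.
\]
\end{theorem}

\begin{proof}
A M\"obius transformation is determined by its values at three points, so $\sum_{m(g)\ge3}m(g)^3\ll A^6$. Put $t_0=A^{7\eps}(1+A^2/p)$. The transformations with $m(g)\le t_0$ contribute $O(t_0^2A^6)$.

The graphs of M\"obius transformations lie in a $3$-dimensional family. For $t_0\le t\le A$, Corollary~\ref{cor:rich} with $\cP=\cA\times\cA$ shows that
\[
|\{g:~m(g)\ge t\}|\ll A^{18\eps}\left(A^6/t^5+A^2/t\right)\ll A^{6+18\eps}/t^5 \,.
\]
It remains to sum over dyadic values of $t$.
\end{proof}

Both terms are needed, as one sees from arithmetic progressions and from $\cA=\F_p$. Over $\R$ such estimates go back to Elekes and Kir\'aly~\cite{EK} and Jones~\cite{Jon}. Fixing one point of each graph and using~\eqref{eq:Lew} gives only $A^7$ in place of $A^6$.

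We next play this moment against an incidence bound for lines. The passage from quintuples to cross-ratios is due to Rudnev~\cite{Rud}, who obtained the exponent $24/11$ over the complex numbers.

\begin{theorem}\label{thm:cross}
Let $\cA\subseteq\F$ with $5\le A\le p^{1/2}$. Then
\[
R(\cA)\ges\min\left\{A^{24/11},\ p^{1/5}A^{8/5}\right\}.
\]
\end{theorem}

\begin{proof}
Let $\cR$ be the set of cross-ratios, and let $\cG\subseteq\cR\times\cR$ be the set of pairs
\[
(x,y)=\left([a_1,a_2,a_3,a_4],[a_1,a_2,a_3,a_5]\right)
\]
arising from distinct $a_1,\ldots,a_5\in\cA$. Two quintuples giving the same pair differ by a M\"obius transformation. Hence the Cauchy inequality and Theorem~\ref{thm:fifth} imply
\[
G\gg A^{10}/Q_5(\cA)\ges A^4 \,.
\]
For such a pair, both $y/x=[a_1,a_2,a_4,a_5]$ and $(1-y)/(1-x)=[a_3,a_2,a_4,a_5]$ belong to $\cR$.

There are at least $G^2/R$ triples $(x,x',y)$ with $(x,y),(x',y)\in\cG$. Each gives an incidence between the point
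\[
\left(\frac yx,\frac{1-y}{1-x'}\right)\in\cR\times\cR
\]
and the line $xX+(1-x')Y=1$, and the incidence determines the triple. There are at most $R^2$ points and $R^2$ lines. By~\eqref{eq:Lew}, or by Theorem~\ref{thm:main} with $d=2$,
\[
A^8/R\les R^{8/3}+R^4/p \,,
\]
which gives the result.
\end{proof}

The minimum is $A^{24/11}$ for $A\le p^{11/32}$, and the bound is superquadratic whenever $A\le p^{1/2-\eps}$. The exponent $8/5$ was obtained for small sets in~\cite{MPRRS}, and~\eqref{eq:Lew} raises it to $2$.

We turn to $J(\cA)$, for which we follow the weighted argument of~\cite[Section~4]{MPSS}. Put
\[
F(x)=|\{(a,b)\in\cA^2:~(a-b)x=1\}|,\qquad \rho=F*F \,,
\]
where $*$ is additive convolution. Both functions are even, and
\[
J(\cA)=\sum_z\rho(z)^2,\qquad \sum_z\rho(z)\le A^4,\qquad \rho(0)\le A^3 \,.
\]

\begin{lemma}\label{lem:mom}
Let $A\le p^{1/2}$. Then
\[
\sum_{z\ne0}\rho(z)^5\les A^{14},\qquad \sum_z\rho(z)^3\les A^9 \,.
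\]
Moreover, every $\cS\subseteq\F$ with $S\le A^2$ satisfies
\[
\sum_z(F*1_\cS)(z)^2\les A^3S^{3/2} \,.
\]
\end{lemma}

\begin{proof}
For $a,a'\in\cA$ and $z\ne0$, let $k(a,a',z)$ count the pairs $b,b'\in\cA$ with $1/(a-b)-1/(a'-b')=z$. These pairs lie on the graph of
\[
g(b)=a'+\frac1z-\frac1{z^2(b-a+1/z)} \,.
\]
The map $g$ determines $z$ up to sign, and then $a$ and $a'$. Also, the sum of all the numbers $k(a,a',z)$ is at most $A^4$. Treating the terms with $k\le2$ separately, we obtain from the H\"older inequality that
\[
\sum_{z\ne0}\rho(z)^5\le A^8\sum_{a,a',z}k(a,a',z)^5\ll A^8\left(Q_5(\cA)+A^4\right)\les A^{14} \,.
\]
The bound for the third moment follows by the Cauchy inequality from the first and fifth moments, together with $\rho(0)\le A^3$.

For the last assertion, let $\cZ=\{z:~t<(F*1_\cS)(z)\le2t\}$ be nonempty. Then $tZ\le A^2S$ and $t\le\min\{A^2,AS\}\le A^{3/2}S^{1/2}$. If $t\le A^{1+\eps}S^{1/2}$, we already have $t^2Z\le A^{3+\eps}S^{3/2}$.

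Otherwise, apply Theorem~\ref{thm:main} with $d=2$ to the points $\cA\times\cZ$ and the hyperbolas $(a-X)(Y-s)=1$, where $a\in\cA$ and $s\in\cS$. This gives
\[
tZ\les(A^2SZ)^{2/3}+AS+AZ(1+AS/p) \,.
\]
Since $AS/p\le S^{1/2}$, the last term can be absorbed. Thus
\[
t^2Z\les A^4S^2/t+ASt\ll A^3S^{3/2} \,.
\]
Summing over dyadic $t$ completes the proof.
\end{proof}

The first and third moments give the threshold bound $J(\cA)\les A^{13/2}$. To pass it we use the eigenvalue method, in an elementary form of the kind introduced by Olmezov~\cite{Olm}.

\begin{theorem}\label{thm:J}
Let $\cA\subseteq\F$ with $A\le p^{1/2}$. Then
\[
J(\cA)\les A^{200/31}=A^{13/2-3/62} \,.
\]
\end{theorem}

\begin{proof}
Write $J=J(\cA)$. The terms with $z=0$ or $\rho(z)\le A^2$ contribute $O(A^6)$. So we may assume that, for some $\tau\ge A^2$, the symmetric set
\[
\cD=\{z\ne0:~\tau<\rho(z)\le2\tau\}
\]
satisfies $J\les\tau^2D$. Then $D\le A^2$, and the fifth moment gives
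\begin{equation}\label{eq:tau}
\tau^3\les A^{14}/J \,.
\end{equation}

Consider
\[
\Sigma=\sum_{x,y,y'}F(x)F(y)F(y')1_\cD(x-y)1_\cD(x-y')\rho(y-y') \,.
\]
We have $\rho(y-y')\ge\sum_{w\in\cD}F(y+w)F(y'+w)$. Two applications of the Cauchy inequality therefore give
\begin{align*}
\Sigma&\ge\sum_xF(x)\sum_{w\in\cD}\Bigl(\sum_yF(y)1_\cD(x-y)F(y+w)\Bigr)^2\\
&\ge\frac1{A^2D}\Bigl(\sum_yF(y)(F*1_\cD)(y)^2\Bigr)^2\ge\frac{\tau^4D^3}{A^6} \,.
\end{align*}
On the other hand, put $s=x-y$ and $s'=x-y'$, and note that
\[
\sum_{s,s'}\Bigl(\sum_xF(x)F(x-s)F(x-s')\Bigr)^2=\sum_z\rho(z)^3\les A^9 \,.
\]
Another application of the Cauchy inequality yields
\begin{equation}\label{eq:eigen}
\tau^8D^6\les A^{21}\sum_{s,s'\in\cD}\rho(s-s')^2 \,.
\end{equation}

In the last sum, the terms with $s=s'$ contribute at most $A^6D$, and those with $\rho(s-s')\le A^2$ at most $A^4D^2$. In the other terms, $s-s'$ lies in one of $O(\log A)$ sets $\cB=\{z\ne0:~\sigma<\rho(z)\le2\sigma\}$ with $\sigma\ge A^2$, and hence $B\le A^2$. Let $N$ be the number of pairs $s,s'\in\cD$ with $s-s'\in\cB$. By Lemma~\ref{lem:mom},
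\[
\tau N\le\sum_{s'\in\cD}\sum_{z\in\cB}\rho(s'+z)=\sum_x(F*1_\cD)(x)(F*1_\cB)(x)\les A^3(DB)^{3/4}
\]
and
\[
\sigma^2B^{3/4}=(\sigma^2B)^{7/12}(\sigma^5B)^{1/6}\les J^{7/12}A^{7/3} \,.
\]
Thus~\eqref{eq:eigen} becomes
\[
\tau^8D^6\les A^{27}D+A^{25}D^2+A^{79/3}J^{7/12}D^{3/4}\tau^{-1} \,.
\]
Since $J\les\tau^2D$, at least one of the inequalities
\[
J^5\les A^{27}\tau^2,\qquad J^4\les A^{25},\qquad J^{14/3}\les A^{79/3}\tau^{3/2}
\]
holds. By~\eqref{eq:tau}, these give the exponents $109/17$, $25/4$ and $200/31$ respectively, and the last is the largest.
\end{proof}

For products of differences, third moment and mixed energy bounds of the same strength lead in~\cite{MPSS} to the exponent $84/13$. The smaller exponent $200/31$ for $J(\cA)$ comes from the fifth moment. We do not claim that it is the best available over $\R$, where~\cite{SZ} can be used.

Finally, we record a consequence for exponential sums.

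\begin{cor}
Let $\cA,\cX\subseteq\F_p$ with $A\le p^{1/2}$, and let $\beta_{a,b}$ be complex numbers with $|\beta_{a,b}|\le1$. Then
\[
\sum_{x\in\cX}\Biggl|\sum_{\substack{a,b\in\cA\\ a\ne b}}\beta_{a,b}\exp\left(\frac{2\pi i\,x(a-b)^{-1}}p\right)\Biggr|\les p^{1/4}X^{3/4}A^{50/31} \,,
\]
where the inverse is taken in $\F_p$.
\end{cor}

\begin{proof}
By orthogonality, the fourth powers of the absolute values of the inner sums add up to at most $pJ(\cA)$ as $x$ runs over $\F_p$. Now apply the H\"older inequality and Theorem~\ref{thm:J}.
\end{proof}

\end{document}
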